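\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}
\setenumerate{label={\rm(\alph*)}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\lebe}{\mathrm{L}}
\newcommand{\sobo}{\dot{\mathrm{W}}}
\newcommand{\trli}{\dot{\mathrm{F}}}
\newcommand{\bd}{\mathrm{BD}}
\newcommand{\ball}{\mathrm{B}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\dist}{dist}
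\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}
\title[Bourgain--Brezis estimates at all exponents]{On Bourgain--Brezis estimates at all exponents for $\bd$--maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that if a vector field in $\lebe^q(\R^n)$, $1<q<\infty$, is the divergence of a bounded symmetric tensor field, then it is the divergence of one which is bounded and has its gradient in $\lebe^q$. Dually, a map whose symmetric gradient is a measure up to an error in $\sobo^{-1,p}$ has bounded deformation up to an error in $\lebe^p$. Both statements hold for all first order operators with finite dimensional null--space; the case $q=n$ is a theorem of Bourgain and Brezis. The same proof covers all canceling operators of constant rank in every critical space $\sobo^{s,q}$, $sq=n$, $1<q<\infty$, and so answers their question on Hodge systems in all degrees.
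\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
The symmetric gradient $\mathcal{E}u$ of a map $u\in\mathrm{C}_c^\infty(\R^n,\R^n)$ controls the full gradient in $\lebe^p$ for $1<p<\infty$, but not in $\lebe^1$, by \textsc{Ornstein}'s Non--inequality \cite{Orn}. What survives at $p=1$ is the Korn--Sobolev Inequality
\begin{align}\label{eq:KS}
\|u\|_{n/(n-1)}\leq c\|\mathcal{E}u\|_{1},
\end{align}
see \cite{ST}. It is the source of the critical properties of the space $\bd$ of maps of bounded deformation. In particular, \textsc{Gmeineder} and \textsc{Rai\c{t}\u{a}} \cite{GR} used its local form to prove that $\bd$--maps are $\lebe^{n/(n-1)}$--differentiable almost everywhere, an exponent which the singular integral approach of \cite{ABC} had not reached. For elliptic operators, both \eqref{eq:KS} and critical differentiability are now known to be equivalent to the cancellation condition of \textsc{Van Schaftingen} \cite{VS,Rai}.

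By duality, \eqref{eq:KS} states that every $b\in\lebe^n(\R^n,\R^n)$ is the divergence of a bounded symmetric field. Calder\'on--Zygmund theory provides a second solution, with gradient in $\lebe^n$. It is a much deeper fact that a single solution has both properties. This was discovered by \textsc{Bourgain} and \textsc{Brezis} for the divergence equation and for Hodge systems \cite{BB1,BB2}, by means of an intricate nonlinear approximation of $\sobo^{1,n}$--functions; see \cite[Sec.~9]{VS} for general operators. Two questions arise. The first is whether the phenomenon depends on the critical exponent at all: if an equation has a bounded solution and a solution in $\sobo^{1,q}$, must it have one in the intersection? The second was asked in \cite{BB2}: is every $l$--form with coefficients in $\sobo^{s,q}$, $sq=n$, the sum of a closed form and of a bounded form in $\sobo^{s,q}$? After work of \textsc{Maz'ya} \cite{Maz} and of \textsc{Bousquet}, \textsc{Mironescu}, and \textsc{Russ} \cite{BMR} on $l=n-1$, this was proved for $q>n-l$ by \textsc{Bousquet}, \textsc{Russ}, \textsc{Wang}, and \textsc{Yung} \cite{BRWY}. To the best of our knowledge the range $q\leq n-l$ has remained open, starting with the curl equation in $\sobo^{3/2,2}(\R^3)$.

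The purpose of this paper is to answer both questions. Let $n\geq2$, and let $\A$ be a homogeneous differential operator with constant coefficients on $\R^n$ between finite dimensional Euclidean spaces $V$ and $W$, with symbol $\A[\xi]$ and formal adjoint $\A^*$. As in \cite{GR}, $\A$ has \emph{FDN} if its null--space in $\mathscr{D}'(\R^n,V)$ is finite dimensional. Our main result is the following:

\begin{theorem}\label{thm:main}
Let $\A$ be of first order and have FDN, and let $1<p,q<\infty$.
\begin{enumerate}
\item Let $u\in\mathscr{S}'(\R^n,V)$ satisfy $\A u=\mu+\di H$, where $\mu$ is a finite $W$--valued measure and $H\in\lebe^p(\R^n,W\otimes\R^n)$. Then $u=u_1+u_2$, where $\A u_1$ is a finite measure,
\begin{align*}
|\A u_1|(\R^n)\leq c|\mu|(\R^n),\qquad\|u_2\|_p\leq c\|H\|_p.
\end{align*}
\item Let $b\in\lebe^q(\R^n,V)$, and suppose that $b=\A^*\sigma_0$ for some $\sigma_0\in\lebe^\infty(\R^n,W)$. Then $b=\A^*\sigma$ for some $\sigma$ with
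\begin{align*}
\|\sigma\|_\infty\leq c\|\sigma_0\|_\infty,\qquad\|\D\sigma\|_q\leq c\|b\|_q.
\end{align*}
\end{enumerate}
The constants depend only on $\A$ and on $p$, respectively $q$.
\end{theorem}

The symmetric gradient has FDN, and its adjoint is minus the divergence on symmetric fields. In the language of plasticity we thus obtain:

\begin{corollary}\label{cor:BD}
Let $1<q<\infty$. If a load $b\in\lebe^q(\R^n,\R^n)$ is balanced by a bounded symmetric stress field, then it is balanced by a bounded symmetric stress field in $\sobo^{1,q}$.
\end{corollary}

For $q=n$, Theorem \ref{thm:main}(b) is the theorem of \textsc{Bourgain} and \textsc{Brezis}. For $q<n$ it appears to be new even when $\A$ is the gradient. Combined with the inequality of \textsc{Meyers} and \textsc{Ziemer} \cite{MZ}, it shows for instance that $\di\sigma=b$ is solvable in $\lebe^\infty\cap\sobo^{1,q}$ whenever $b\in\lebe^q(\R^n)$ satisfies $\int_{\ball_\rho(x)}|b|\leq c\rho^{n-1}$ for all balls. Part (a) says that the compatible fields $\A u$ are K--closed in the couple $(\lebe^1,\sobo^{-1,p})$, although the natural projection onto them is unbounded in $\lebe^1$. For the couple $(\lebe^1,\lebe^p)$, results of this kind go back to \textsc{Bourgain} \cite{Bou}. His argument applies H\"older's inequality on an exceptional set, which has no counterpart for a negative Sobolev norm.

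The general result involves the following condition from \cite{AR}, cp.\ \cite{RW,ADHR}. For $1\leq\kappa\leq n-1$, the operator $\A$ is \emph{$\kappa$--vanishing} if for each $e\in W\setminus\{0\}$ there is a $\kappa$--dimensional subspace $L\subset\R^n$ such that
\begin{align*}
e\notin\im\A[\xi]\qquad\text{for all }\xi\in L\setminus\{0\}.
\end{align*}
For $\kappa=1$ this is the cancellation condition $\bigcap_{\xi\neq0}\im\A[\xi]=\{0\}$. We write $\trli^s_{q,r}$ for the homogeneous Triebel--Lizorkin spaces, a scale which contains all the spaces $\sobo^{s,q}$. They are defined modulo polynomials; when $sq=n$ we use representatives in $\mathrm{BMO}$.

\begin{theorem}\label{thm:general}
Let $\A$, of any positive order, have constant rank on $\R^n\setminus\{0\}$. Let $1<q,r<\infty$ and $Y:=\trli^s_{q,r}(\R^n,W)$.
\begin{enumerate}
\item Let $\A$ be $\kappa$--vanishing and $sq>n-\kappa$. If $\sigma_0\in\lebe^\infty$ and $\sigma_1\in Y$ satisfy $\A^*\sigma_0=\A^*\sigma_1$ modulo polynomials, then there is $\sigma\in\lebe^\infty\cap Y$ with
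\begin{align*}
\A^*\sigma=\A^*\sigma_0,\qquad\|\sigma\|_\infty\leq c\|\sigma_0\|_\infty,\qquad\|\sigma\|_Y\leq c\|\sigma_1\|_Y.
\end{align*}
\item Let $sq=n$. Then $\A$ is canceling if and only if for each $\sigma_1\in Y$ there is $\sigma\in\lebe^\infty\cap Y$ with $\A^*\sigma=\A^*\sigma_1$. In this case one can achieve $\|\sigma\|_\infty+\|\sigma\|_Y\leq c\|\sigma_1\|_Y$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:Hodge}
Let $1\leq l\leq n-1$, $1<q<\infty$, and $sq=n$. For every $l$--form $\varphi$ with coefficients in $\sobo^{s,q}(\R^n)$ there is an $l$--form $\psi$ with $\mathrm{d}\psi=\mathrm{d}\varphi$ and $\|\psi\|_\infty+\|\psi\|_{\sobo^{s,q}}\leq c\|\varphi\|_{\sobo^{s,q}}$.
\end{corollary}

The restriction $sq>n-\kappa$ cannot be dropped. For the curl equation on $\R^3$, the conclusion of Theorem \ref{thm:general}(a) holds in $\sobo^{1,q}$ for $q>2$ and fails for $q=2$; see Remark \ref{rk:insuff}. We do not claim that the range is optimal for every operator.

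Our proof does not use the approximation lemma of \cite{BB2}. Its starting point is a dichotomy due to \textsc{Ayoush}, \textsc{Stolyarov}, and \textsc{Wojciechowski} \cite{ASW} and to \textsc{Stolyarov} \cite{Sto}: from one scale to the next, a compatible field either gains mass or has an almost constant direction, and in the second case it cannot concentrate quickly. We prove a pointwise version that tolerates an error of negative order, testing on slabs in the manner of \cite{RW}. The decomposition is then obtained by thresholding, as in the work of \textsc{Cohen}, \textsc{Dahmen}, \textsc{Daubechies}, and \textsc{DeVore} on $\mathrm{BV}$ \cite{CDDD}. Their use of the coarea formula is replaced by a monotonicity argument.

Section \ref{sec:prel} contains the notation, the examples of vanishing operators, and the pointwise growth inequality. The theorems are proved in Section \ref{sec:proof}.

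\section{Preliminaries}\label{sec:prel}
We write $\hat f(\xi)=\int f(x)\mathrm{e}^{-\mathrm{i}x\cdot\xi}\dif x$ and denote the centred maximal operator by $M$. For a kernel $K$ and $t>0$ we put $K_t:=t^{-n}K(\cdot/t)$. If $\A$ has constant rank, the orthogonal projection $\Pi(\xi)$ onto $\im\A[\xi]$ is smooth, even, and $0$--homogeneous on $\R^n\setminus\{0\}$, and the Moore--Penrose inverse of $\A[\xi]$ is smooth and homogeneous. We call $\A$ \emph{elliptic} if $\A[\xi]$ is injective for all $\xi\neq0$.

Part (a) of the next lemma is contained in \cite[Thm.~2.3]{AR}. We include an elementary proof.

\begin{lemma}\label{lem:examples}
\begin{enumerate}
\item A first order operator with FDN is elliptic and $(n-1)$--vanishing.
\item For $1\leq l\leq n-1$, the codifferential $\mathrm{d}^*$ on $(l+1)$--forms has constant rank and is $l$--vanishing.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) If $\A[\xi]v=0$, then all maps $(\xi\cdot x)^jv$ lie in the null--space, so $\A$ is elliptic. By FDN there is $j_0$ such that the null--space contains no non--zero homogeneous polynomial of degree above $j_0$. Suppose that $\A[\xi_i]v_i=e\neq0$ for pairwise non--parallel $\xi_1,\dots,\xi_N$, and put
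\begin{align*}
\mathcal{R}_j:=\Big\{\alpha\in\R^N\colon\sum_i\alpha_i(\xi_i\cdot x)^j\equiv0\Big\}.
\end{align*}
Choose $v\in V$ orthogonal to none of the $v_i$. If $j\geq j_0$ and $\alpha\in\mathcal{R}_j$, then $\sum_i\alpha_i(\xi_i\cdot x)^{j+1}v_i$ lies in the null--space and so vanishes. Hence $(\alpha_i\,v\cdot v_i)_i\in\mathcal{R}_{j+1}$. But $\mathcal{R}_j=\{0\}$ for $j\geq N-1$, since $N-1$ suitable directional derivatives remove all terms of the sum except a given one. Therefore $\mathcal{R}_{j_0}=\{0\}$, which bounds $N$. Thus $e\in\im\A[\xi]$ holds on finitely many lines only, and some hyperplane contains none of them.

(b) The image of the symbol consists of the $l$--covectors $e$ with $\iota_\xi e=0$. If $e\neq0$, it restricts to a volume form on some coordinate $l$--plane $L$, and then $\iota_\xi e\neq0$ for $\xi\in L\setminus\{0\}$.
\end{proof}

A distribution has \emph{annular spectrum} if its Fourier transform has compact support in $\R^n\setminus\{0\}$, and $\mathscr{Z}$ denotes the Schwartz maps with annular spectrum. From now on we fix $1<q,r<\infty$ and $s>0$, and set
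\begin{align*}
p:=q',\qquad\gamma:=sq,\qquad X:=\trli^{-s}_{p,r'}(\R^n,W).
\end{align*}
We use the following standard facts, see \cite[Ch.~5]{Tri}. The space $\mathscr{Z}$ is dense in $X$, and $X^*=Y$. For integer $s$ we have $\sobo^{\pm s,q}=\trli^{\pm s}_{q,2}$, and otherwise $\sobo^{s,q}=\trli^s_{q,q}$. Let $R\geq2$ be a power of two and $\ell_k:=R^{-k}$, $k\in\Z$. For a scalar or matrix valued $K\in\mathscr{Z}$, the Fefferman--Stein inequality gives
\begin{align}\label{eq:LP}
\big\|(\ell_k^sK_{\ell_k}*h)_k\big\|_{\lebe^p(\ell^{r'})}\leq c\|h\|_X,\qquad
\Big\|\sum_kK_{\ell_k}*v_k\Big\|_X\leq c\big\|(\ell_k^sv_k)_k\big\|_{\lebe^p(\ell^{r'})}.
\end{align}
We also note that a polynomial vanishes if it is a finite sum of $\lebe^q$--maps and of derivatives of $\mathrm{BMO}$--maps. Indeed, its integral against $\varphi(\cdot/t)$ is then $o(t^n)$ as $t\to\infty$, for each test function $\varphi$.

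\emph{Constants denoted by $C$ do not depend on $R$, whereas those denoted by $c$ may.} The value of $R$ will be fixed in Section \ref{sec:proof}. We choose radial kernels $\phi\in\mathscr{S}$ and $K\in\mathscr{Z}$ such that $\hat\phi=1$ on $\ball_1$, $\hat\phi=0$ outside $\ball_2$, and $\hat K=1$ on $\{1\leq|\xi|\leq2R\}$.

Let $P_t(x)=C_nt(t^2+|x|^2)^{-(n+1)/2}$ be the Poisson kernel. Then $P_t*P_{t'}=P_{t+t'}$, and
\begin{align}\label{eq:compare}
(t'/t)^nP_{t'}\leq P_t\leq(t/t')P_{t'}\qquad\text{for }t'\leq t.
\end{align}
If $v$ is the convolution of $P_t$ with a non--negative function $w$, then $v\leq Mw$, and we have the Harnack inequality
\begin{align}\label{eq:harnack}
v(y)\leq(1+|x-y|/t)^{n+1}v(x).
\end{align}

Until the end of the proof of Proposition \ref{prop:split}, $\A$ has constant rank and is $\kappa$--vanishing, and we consider
\begin{align}\label{eq:data}
f=g+h,\qquad\Pi(\D)f=f,
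\end{align}
where $g\in\lebe^1(\R^n,W)\setminus\{0\}$ and $h\in\lebe^p(\R^n,W)$ have annular spectrum. With $t_k:=\ell_k-\ell_{k+1}\in[\ell_k/2,\ell_k]$, we define
\begin{align*}
g_k&:=P_{\ell_k}*g,&\theta_k&:=P_{\ell_k}*|g_k|,&\eta_k&:=P_{\ell_k}*|K_{\ell_k}*h|,\\
D_k&:=P_{t_k}*|g_{k+1}|-|g_k|,&d_k&:=P_{\ell_k}*D_k,&Q_k&:=P_{2t_k}.
\end{align*}
Thus $\theta_k>0$ is the density of $g$ at scale $\ell_k$, and $D_k\geq0$ is the mass that becomes visible at the next scale. The semigroup property and a telescoping sum give
\begin{align}\label{eq:mass}
Q_k*\theta_{k+1}=P_{\ell_k+t_k}*|g_{k+1}|=\theta_k+d_k,\qquad\sum_k\int d_k=\sum_k\int D_k\leq\|g\|_1.
\end{align}
In particular, $\theta_k\leq2R\,\theta_{k+1}$ by \eqref{eq:compare}. The constraint in \eqref{eq:data} enters the estimates for $\theta_k$ only through the next result.

\begin{proposition}[Growth Inequality]\label{prop:growth}
There is a constant $C_0$, depending only on $\A$, such that for all $k$, everywhere in $\R^n$,
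\begin{align*}
\theta_{k+1}\leq C_0R^{n-\kappa}\theta_k+c\,(D_k+d_k+\eta_k).
\end{align*}
\end{proposition}
\begin{proof}
After a translation and a dilation it suffices to consider $k=0$ and the point $x=0$. Put $\mu:=|g_1|$ and $m:=\int P_{t_0}\mu$. By \eqref{eq:compare} and \eqref{eq:mass}, $m\leq C(\theta_0+d_0)(0)$. Choose a unit vector $e$ with $e\cdot g_0(0)=|g_0(0)|$. Then
\begin{align*}
|g_1-e\mu|^2=2\mu\,(\mu-e\cdot g_1),\qquad\int P_{t_0}\,(\mu-e\cdot g_1)=D_0(0),
\end{align*}
so the Cauchy--Schwarz inequality yields
\begin{align}\label{eq:flat}
\int P_{t_0}|g_1-e\mu|\leq\sqrt{2mD_0(0)}.
\end{align}
By $\kappa$--vanishing and compactness of the unit sphere of $W$, there are $\varepsilon\in(0,1)$, depending only on $\A$, and a $\kappa$--dimensional subspace $L$, depending on $e$, such that
\begin{align}\label{eq:cone}
|e-\Pi(\xi)e|\geq\varepsilon\qquad\text{whenever }\xi\neq0\text{ and }\dist(\xi,L)\leq\varepsilon|\xi|.
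\end{align}

Fix a radial Schwartz function $\zeta\geq0$ with $\zeta\geq1$ on $\ball_1$ and $\hat\zeta$ supported in $\ball_1$. Given $1/R\leq\rho\leq1$, define
\begin{align*}
\Phi(x):=\zeta(x'/\rho+x''),\qquad x=x'+x''\in L\oplus L^\perp.
\end{align*}
Then $\Phi\geq\one_{\ball_\rho}$ and $\int(1+|x|)^{n+1}\Phi\dif x\leq C\rho^\kappa$. The latter bound implies $|\Phi*\phi_\varepsilon|\leq C\rho^\kappa P_{t_0}$. On the spectrum of $\Phi^\sharp:=\Phi-\Phi*\phi_\varepsilon$ we have $1/\varepsilon\leq|\xi|\leq R$ and $\dist(\xi,L)\leq1\leq\varepsilon|\xi|$. By \eqref{eq:cone}, the formula
\begin{align*}
\hat T(\xi):=\widehat{\Phi^\sharp}(\xi)\,\frac{e-\Pi(\xi)e}{|e-\Pi(\xi)e|^2}
\end{align*}
therefore defines a map $T\in\mathscr{Z}$ whose Schwartz seminorms are bounded in terms of $\A$ and $R$. It satisfies $e\cdot T=\Phi^\sharp$ and $\Pi(\D)T=0$. Hence $\int T\cdot(P_{\ell_1}*f)=0$, and since $\hat K=1$ on the spectrum of $T$,
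\begin{align*}
\int\Phi^\sharp\mu=\int T\cdot(e\mu-g_1)-\int(P_{\ell_1}*T)\cdot(K*h).
\end{align*}
Both $|T|$ and $|P_{\ell_1}*T|$ are bounded by $cP_1$. Using \eqref{eq:flat}, we arrive at
\begin{align}\label{eq:balls}
\int_{\ball_\rho}\mu\leq\int\Phi\mu\leq C\rho^\kappa m+c\big(\sqrt{mD_0(0)}+\eta_0(0)\big).
\end{align}
Finally,
\begin{align*}
P_{\ell_1}\leq C\sum_{1\leq2^j\leq R}R^n2^{-j(n+1)}\one_{\ball_{2^j/R}}+CP_{t_0}.
\end{align*}
We integrate this against $\mu$, apply \eqref{eq:balls} to each ball, and use Young's inequality. This gives $\theta_1(0)\leq CR^{n-\kappa}m+c(D_0+\eta_0)(0)$, and the claim follows from the bound on $m$.
\end{proof}

We shall also need a bounded weight which grows like $a^{p-1}$ near zero and saturates slowly.

\begin{lemma}\label{lem:Gamma}
Let $\beta:=1/(2n+2)$ and
\begin{align*}
\Gamma(a):=\tfrac12a^{p-1}\quad\text{for }0<a\leq1,\qquad\Gamma(a):=1-\tfrac12a^{-\beta}\quad\text{for }a\geq1.
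\end{align*}
There is $\delta=\delta(n,p)\in(0,1)$ such that, for all $a>0$ and $1\leq t\leq2$,
\begin{align*}
a\big(\Gamma(2a)-\Gamma(a)\big)\geq\delta\min\{a,1\}^p,\qquad\int P_t(z)\,\Gamma\big(a(1+|z|)^{-n-1}\big)\dif z\geq\Gamma(\delta a).
\end{align*}
\end{lemma}
\begin{proof}
The function $a(\Gamma(2a)-\Gamma(a))$ is positive and continuous. It is a multiple of $a^p$ for $a\leq1/2$ and of $a^{1-\beta}$ for $a\geq1$. This gives the first inequality. Denote the integral by $J(a)$. We have $1-\Gamma(a)\leq a^{-\beta}$ for all $a>0$, and $\int P_t(z)(1+|z|)^{1/2}\dif z\leq C$. Hence $1-J(a)\leq Ca^{-\beta}$, so there is $a_0\geq1$ such that $J(a)\geq\Gamma(a/a_0)$ for $a\geq a_0$. For $a\leq a_0$, integration over $\ball_1$ alone gives $J(a)\geq C^{-1}a^{p-1}$. In both cases $J(a)\geq\Gamma(\delta a)$ if $\delta$ is small.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:general}}\label{sec:proof}
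We assume $\gamma>n-\kappa$. Let $C_1=C_1(n)$ be such that
\begin{align}\label{eq:mean}
v\leq C_1P_t*v\qquad\text{for }\ell_k\leq t\leq2\ell_k,
\end{align}
whenever $v\geq0$ satisfies $v(x)\leq2^{n+1}v(y)$ for $|x-y|\leq\ell_k$. We now fix $R$ so large that
\begin{align}\label{eq:R}
C_0R^{n-\kappa-\gamma}\leq\delta/4,\qquad C_1R^{-s}\leq1/2.
\end{align}
Given $\lambda>0$, we compare $\theta_k$ with the threshold $\tau_k:=\lambda\ell_k^{-\gamma}$. It is normalized so that
\begin{align}\label{eq:scaling}
\ell_k^{sp}\tau_k^{p-1}=\lambda^{p-1}.
\end{align}
We set
\begin{align*}
a_k:=\theta_k/\tau_k,\qquad\Omega_k:=\{a_k>1\},\qquad A_k:=\ell_k^s\min\{\theta_k,\tau_k\},\qquad S:=\sum_kA_k,
\end{align*}
and
\begin{align*}
I:=\sum_k\int\tau_k\min\{a_k,1\}^p=\lambda^{1-p}\sum_k\int A_k^p.
\end{align*}
Since $g$ has annular spectrum, it lies in $\lebe^p\cap\lebe^\infty$, and $\|g_k\|_p$ decays faster than any power of $\ell_k^{-1}$ as $k\to-\infty$. Consequently $S\in\lebe^p$, and $\Omega_k=\emptyset$ for large $k$. Moreover,
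\begin{align}\label{eq:IS}
\sum_k\tau_k|\Omega_k|\leq I\leq\lambda^{1-p}\|S\|_p^p<\infty.
\end{align}
The error $h$ will be measured by $h^*:=\sup_k\ell_k^s\eta_k$. By the maximal theorem and \eqref{eq:LP}, $\|h^*\|_p\leq c\|h\|_X$. No constant below depends on $\lambda$.

We first bound $I$ in terms of $S$. The idea is that the mass weighted by $\Gamma(a_k)$ decreases with $k$, except where new mass appears or where $h$ dominates.

\begin{lemma}\label{lem:monotone}
We have $I\leq c\|g\|_1+c\lambda^{1-p}\big(\|h^*\|_p^p+\|h^*\|_p^{p-1}\|S\|_p\big)$.
\end{lemma}
\begin{proof}
Put $U_k:=\int\theta_k\Gamma(a_k)$, so that $0\leq U_k\leq\|g\|_1$. By \eqref{eq:harnack} and Lemma \ref{lem:Gamma}, $\Gamma(\delta a_k)\leq Q_k*\Gamma(a_k)$. Hence \eqref{eq:mass} gives
\begin{align}\label{eq:step}
\int\theta_{k+1}\Gamma(\delta a_k)\leq\int(Q_k*\theta_{k+1})\Gamma(a_k)\leq U_k+\int d_k.
\end{align}
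At a point where $2a_{k+1}>\delta a_k$, \eqref{eq:R} implies $C_0R^{n-\kappa}\theta_k\leq\theta_{k+1}/2$. By Proposition \ref{prop:growth}, such a point either satisfies $\theta_{k+1}\leq c(D_k+d_k)$, or belongs to
\begin{align*}
\Sigma_{k+1}:=\{\theta_{k+1}\leq c\,\ell_{k+1}^{-s}h^*\}.
\end{align*}
Thus, at every point,
\begin{align*}
\theta_{k+1}\Gamma(2a_{k+1})\leq\theta_{k+1}\Gamma(\delta a_k)+c(D_k+d_k)+c\one_{\Sigma_{k+1}}\theta_{k+1}\min\{a_{k+1},1\}^{p-1}.
\end{align*}
By Lemma \ref{lem:Gamma}, the integral of the left--hand side is at least $U_{k+1}+\delta\int\tau_{k+1}\min\{a_{k+1},1\}^p$. We use \eqref{eq:step}, sum over $k$, and recall \eqref{eq:mass} to obtain
\begin{align}\label{eq:summed}
I\leq c\|g\|_1+c\sum_k\int_{\Sigma_k}\theta_k\min\{a_k,1\}^{p-1}.
\end{align}
On $\Sigma_k\setminus\Omega_k$, the integrand equals $\lambda^{1-p}A_k^p\leq c\lambda^{1-p}(h^*)^{p-1}A_k$. These sets therefore contribute at most $c\lambda^{1-p}\|h^*\|_p^{p-1}\|S\|_p$. On $\Sigma_k\cap\Omega_k$ we have $\ell_k^s\tau_k\leq ch^*$, and by \eqref{eq:scaling} the integrand is
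\begin{align*}
\theta_k\leq c\,\ell_k^{-s}h^*=c\lambda^{1-p}h^*\,(\ell_k^s\tau_k)^{p-1}.
\end{align*}
The numbers $\ell_k^s\tau_k$ form a geometric progression with ratio $R^{\gamma-s}>1$. At each point, the sum of these terms is thus at most $c\lambda^{1-p}(h^*)^p$. Inserting both bounds in \eqref{eq:summed} proves the lemma.
\end{proof}

The converse bound is a variant of the inequality of \textsc{Muckenhoupt} and \textsc{Wheeden} \cite{MW}. Its proof also uses the splitting argument of \textsc{Hedberg} \cite{Hed}.

\begin{lemma}\label{lem:MW}
We have $\|S\|_p^p\leq c\lambda^{p-1}(I+\|g\|_1)$.
\end{lemma}
\begin{proof}
Put $\tilde d_k:=\tau_{k+1}\one_{\Omega_k}+\min\{d_k,\tau_{k+1}\}$. By \eqref{eq:mass},
\begin{align}\label{eq:decay}
Q_k*A_{k+1}\leq\ell_{k+1}^s\min\{\theta_k+d_k,\tau_{k+1}\}\leq R^{-s}\big(A_k+\ell_k^s\tilde d_k\big).
\end{align}
The function $\tilde d:=\sum_k\tilde d_k$ has integral at most $c(I+\|g\|_1)$, by \eqref{eq:mass} and \eqref{eq:IS}. Also $\tilde d_k\leq c\min\{\tilde d,\lambda\ell_k^{-\gamma}\}$. Splitting the sum where the two entries of the minimum are comparable, we find
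\begin{align}\label{eq:hedberg}
S':=\sum_k\ell_k^s\tilde d_k\leq c\lambda^{1/q}\tilde d^{1/p},\qquad\text{so that}\qquad\|S'\|_p^p\leq c\lambda^{p-1}(I+\|g\|_1).
\end{align}
Let $\Psi\geq0$ with $\|\Psi\|_q=1$, and put $\Psi_k:=\sup_{j\leq k}P_{\ell_j}*\Psi$. This sequence is non--decreasing and bounded by $M\Psi$. By \eqref{eq:harnack}, the inequality \eqref{eq:mean} applies both to $A_k$ and to $\Psi_k$. The first fact gives
\begin{align*}
\int S\Psi\leq C_1J,\qquad\text{where }J:=\sum_k\int A_k\Psi_k\leq\int S\,M\Psi<\infty.
\end{align*}
The second fact, together with \eqref{eq:decay} and \eqref{eq:R}, gives
\begin{align*}
\int A_{k+1}\Psi_k\leq C_1\int(Q_k*A_{k+1})\Psi_k\leq\frac12\int\big(A_k+\ell_k^s\tilde d_k\big)\Psi_k.
\end{align*}
We add $\int A_{k+1}(\Psi_{k+1}-\Psi_k)$ to both sides and sum over $k$. It follows that
\begin{align*}
J\leq\frac12J+\int\Big(S'+\sup_kA_k\Big)M\Psi.
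\end{align*}
By duality and the maximal theorem, $\|S\|_p\leq c\|S'\|_p+c\|\sup_kA_k\|_p$. Since $\|\sup_kA_k\|_p^p\leq\lambda^{p-1}I$, the claim follows from \eqref{eq:hedberg}.
\end{proof}

As $\|S\|_p$ is finite, the two lemmas, Young's inequality, and \eqref{eq:IS} give our key estimate
\begin{align}\label{eq:key}
\lambda^{p-1}\sum_k\tau_k|\Omega_k|\leq\lambda^{p-1}I\leq\|S\|_p^p\leq c\big(\lambda^{p-1}\|g\|_1+\|h\|_X^p\big).
\end{align}
We can now split $f$ into compatible parts.

\begin{proposition}\label{prop:split}
Let $\gamma>n-\kappa$, and let $f=g+h$ be as in \eqref{eq:data}. Then $f=f_1+f_2$, where $f_1,f_2$ have annular spectrum, $\Pi(\D)f_i=f_i$, and
\begin{align}\label{eq:split}
\|f_1\|_1\leq c\|g\|_1,\qquad\|f_2\|_X\leq c\|h\|_X.
\end{align}
If $f\in\mathscr{Z}$, then $f_1,f_2\in\mathscr{Z}$. If $\gamma=n$, then moreover
\begin{align}\label{eq:critical}
\|f\|_X\leq c\big(\|g\|_1+\|h\|_X\big).
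\end{align}
\end{proposition}
\begin{proof}
Let $\Delta_k$ be convolution with $\phi_{\ell_{k+1}}-\phi_{\ell_k}$, and let $Z\in\mathscr{Z}$ be the matrix valued kernel with $\hat Z=\hat K\Pi$. Then $Z_{\ell_k}*\Delta_kf=\Delta_kf$. For $\lambda>0$ and $\chi_k:=\one_{\Omega_{k+1}}$ we define
\begin{align*}
f_1:=\sum_kZ_{\ell_k}*(\chi_k\Delta_kf),\qquad f_2:=\sum_kZ_{\ell_k}*\big((1-\chi_k)\Delta_kf\big).
\end{align*}
These sums are finite, so the qualitative assertions are clear.

We record two pointwise bounds. The kernel with Fourier transform
\begin{align*}
\mathrm{e}^{|\xi|}\hat\phi=2\cosh(|\xi|)\hat\phi-\mathrm{e}^{-|\xi|}\hat\phi
\end{align*}
is a Schwartz function minus $\phi*P_1$, hence is bounded in modulus by $CP_1$. Together with $\theta_k\leq2R\,\theta_{k+1}$ this gives
\begin{align}\label{eq:gbound}
|\phi_{\ell_k}*g|\leq c\min\{\theta_k,\theta_{k+1}\},\qquad|\Delta_kg|\leq c\,\theta_{k+1}.
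\end{align}
Since $\Delta_kh=\Delta_k(K_{\ell_k}*h)$, we also have
\begin{align}\label{eq:hbound}
|\Delta_kh|+|Z_{\ell_k}*\Delta_kh|\leq c\,\eta_k\leq c\,\ell_k^{-s}h^*.
\end{align}

By \eqref{eq:gbound}, $\ell_k^s(1-\chi_k)|\Delta_kg|\leq cA_{k+1}$. So \eqref{eq:LP} and \eqref{eq:key} yield
\begin{align}\label{eq:f2}
\|f_2\|_X^p\leq c\big(\|S\|_p^p+\|h\|_X^p\big)\leq c\big(\lambda^{p-1}\|g\|_1+\|h\|_X^p\big).
\end{align}
To estimate $f_1$, we write $\mathcal{C}_kv:=Z_{\ell_k}*(\chi_kv)-\chi_kZ_{\ell_k}*v$ and decompose
\begin{align*}
f_1=\sum_k\chi_k\Delta_kg+\sum_k\mathcal{C}_k\Delta_kg+\sum_k(\chi_k+\mathcal{C}_k)\Delta_kh=:\mathbf{I}+\mathbf{II}+\mathbf{III}.
\end{align*}
We have $\chi_k=0$ for large $k$, and $\phi_{\ell_k}*g=0$ for large $-k$. Summation by parts thus gives
\begin{align*}
\mathbf{I}=\sum_k\big(\one_{\Omega_k}-\one_{\Omega_{k+1}}\big)\,\phi_{\ell_k}*g.
\end{align*}
At a point which lies in exactly one of $\Omega_k$ and $\Omega_{k+1}$, \eqref{eq:gbound} shows that $|\phi_{\ell_k}*g|\leq c\tau_k$. Hence $\|\mathbf{I}\|_1\leq c\sum_k\tau_k|\Omega_k|\leq cI$.

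Similarly, if $\chi_k(x)\neq\chi_k(y)$, then one of the two points lies in $\Omega_{k+1}$ and the other does not. By \eqref{eq:harnack}, $\theta_{k+1}(y)\leq\tau_{k+1}(1+|x-y|/\ell_{k+1})^{n+1}$ in this case. Since $Z$ decays rapidly,
\begin{align*}
\|\mathcal{C}_k\Delta_kg\|_1\leq c\iint|Z_{\ell_k}(x-y)|\,|\chi_k(x)-\chi_k(y)|\,\theta_{k+1}(y)\dif x\dif y\leq c\,\tau_{k+1}|\Omega_{k+1}|,
\end{align*}
whence $\|\mathbf{II}\|_1\leq cI$.

Finally, a geometric sum is controlled by its largest term, so $(\sum_k\ell_k^{-s}\chi_k)^q\leq c\sum_k\ell_k^{-\gamma}\chi_k$. By \eqref{eq:hbound}, H\"older's inequality, and \eqref{eq:IS},
\begin{align*}
\|\mathbf{III}\|_1\leq c\int h^*\sum_k\ell_k^{-s}\chi_k\leq c\|h^*\|_p\,(I/\lambda)^{1/q}\leq c\big(I+\lambda^{1-p}\|h\|_X^p\big).
\end{align*}
In view of \eqref{eq:key}, we have shown that
\begin{align}\label{eq:f1}
\|f_1\|_1\leq c\big(\|g\|_1+\lambda^{1-p}\|h\|_X^p\big).
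\end{align}
If $h\neq0$, the choice $\lambda^{p-1}=\|h\|_X^p/\|g\|_1$ in \eqref{eq:f2} and \eqref{eq:f1} gives \eqref{eq:split}. If $h=0$, we take $f_1=f$.

For $\gamma=n$, note that $\theta_k\leq C_n\ell_k^{-n}\|g\|_1$. With $\lambda=C_n\|g\|_1$, all sets $\Omega_k$ are empty. Then $f=f_2$, and \eqref{eq:f2} becomes \eqref{eq:critical}.
\end{proof}

The proposition holds trivially for $g=0$ as well. The theorems now follow by duality and weak compactness.

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $\mathscr{Y}:=\{f\in\mathscr{Z}\colon\Pi(\D)f=f\}$. Using the Moore--Penrose inverse, we see that $\mathscr{Y}=\{\A u\colon u\in\mathscr{Z}\}$. Define $\Lambda(f):=\langle\sigma_1,f\rangle$ for $f\in\mathscr{Y}$, and let $f=g+h$ with $g,h\in\mathscr{Z}$.

In case (a), we also have $\Lambda=\langle\sigma_0,\cdot\rangle$ on $\mathscr{Y}$. By \eqref{eq:split},
\begin{align}\label{eq:Lambda}
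|\Lambda(f)|\leq|\langle\sigma_0,f_1\rangle|+|\langle\sigma_1,f_2\rangle|\leq m_0\|g\|_1+m_1\|h\|_X,
\end{align}
where $m_0=c\|\sigma_0\|_\infty$ and $m_1=c\|\sigma_1\|_Y$. In case (b), if $\A$ is canceling, we take $\kappa=1$. Then \eqref{eq:critical} gives $|\Lambda(f)|\leq m_0\|g\|_1+m_1\|h\|_X$ with $m_0=m_1=c\|\sigma_1\|_Y$.

In either case, $\Lambda$ is dominated on $\mathscr{Y}$ by the seminorm
\begin{align*}
f\mapsto\inf\big\{m_0\|g\|_1+m_1\|h\|_X\colon f=g+h,\ g,h\in\mathscr{Z}\big\}.
\end{align*}
By the Hahn--Banach Theorem, it has an extension to $\mathscr{Z}$ which is dominated both by $m_0\|\cdot\|_1$ and by $m_1\|\cdot\|_X$. By the first bound, the extension is represented by some $\sigma$ with $\|\sigma\|_\infty\leq m_0$. By the second, $\|\sigma\|_Y\leq cm_1$. Since $\sigma$ represents $\Lambda$ on $\mathscr{Y}$, the distribution $\A^*(\sigma-\sigma_0)$, respectively $\A^*(\sigma-\sigma_1)$, annihilates $\mathscr{Z}$. It is therefore a polynomial, and it vanishes because it is a sum of derivatives of $\mathrm{BMO}$--maps.

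It remains to see that cancellation is necessary in (b). Let $e\neq0$ belong to $\im\A[\xi]$ for all $\xi\neq0$. If $\A^*(\sigma-\sigma_1)=0$, then the Fourier transform of $e\cdot(\sigma-\sigma_1)$ is supported at the origin. So this function is a polynomial in $\mathrm{BMO}$, hence constant. But $\trli^{n/q}_{q,r}$ contains unbounded functions $\varphi$, and for $\sigma_1=\varphi e$ no bounded $\sigma$ exists.
\end{proof}

Corollary \ref{cor:Hodge} is the case $\A=\mathrm{d}^*$ of Theorem \ref{thm:general}(b), by Lemma \ref{lem:examples}(b).

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:examples}(a), $\A$ is elliptic and we may take $\kappa=n-1$. With $s=1$ and $r=2$, the condition $sq>n-\kappa$ holds for all $q>1$.

(a) Here we take $q=p'$. For $j\geq1$ put $\psi^j:=\phi_{1/j}-\phi_j$. The maps $g^j:=\psi^j*\mu$ and $h^j:=\psi^j*\di H$ have annular spectrum, and their sum $\A(\psi^j*u)$ satisfies \eqref{eq:data}. Moreover $\|g^j\|_1\leq C|\mu|(\R^n)$ and $\|h^j\|_X\leq c\|H\|_p$. Proposition \ref{prop:split}, ellipticity, and Mikhlin's theorem give
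\begin{align*}
g^j+h^j=f_1^j+\A u_2^j,\qquad\|f_1^j\|_1\leq c|\mu|(\R^n),\qquad\|u_2^j\|_p\leq c\|H\|_p.
\end{align*}
The left--hand side converges to $\mu+\di H=\A u$ in the sense of distributions. Along a subsequence, $f_1^j$ converges weakly--$*$ to a measure $\mu_1$, and $u_2^j$ converges weakly in $\lebe^p$ to some $u_2$. The estimates pass to the limit, and $u_1:=u-u_2$ satisfies $\A u_1=\mu_1$.

(b) By ellipticity and Mikhlin's theorem there is $\sigma_1\in\trli^1_{q,2}$ with $\A^*\sigma_1=b$ modulo polynomials and $\|\sigma_1\|_{\trli^1_{q,2}}\leq c\|b\|_q$. Let $\sigma$ be given by Theorem \ref{thm:general}(a). Then $\D\sigma$ differs by a polynomial from a map whose $\lebe^q$--norm is at most $c\|b\|_q$. As $\sigma$ is bounded, this polynomial vanishes.
\end{proof}

\begin{remark}[Sharpness of the range and insufficiency of ellipticity]\label{rk:insuff}
The operator $\curl$ on $\R^3$ is $1$--vanishing, so Theorem \ref{thm:general}(a) applies to it in $\sobo^{1,q}$ for $q>2$. We show that there is $b\in\lebe^2(\R^3,\R^3)$ which is the curl of a bounded field, but not of a field in $\lebe^\infty\cap\sobo^{1,2}$. Then Theorem \ref{thm:main}(b) fails for the elliptic operator $(\di,\curl)$. Indeed, if $b=\curl\sigma-\D\pi$ with $\pi$ bounded, then $\pi$ is harmonic and so constant.

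Write $x=(y,z)\in\R^2\times\R$. Let $w\neq0$ be a real Schwartz function on $\R$ with $\hat w$ supported in $(-1,1)$, and let $\chi\in\mathrm{C}_c^\infty(\ball_2)$ equal $1$ on $\ball_1\subset\R^2$. For a positive integer $N$, let $\zeta_k(y)$ be the continuous function which equals $1$ for $|y|\leq4^{-k-N}$, vanishes for $|y|\geq4^{-k}$, and is affine in $\log|y|$ in between. Put
\begin{align*}
\sigma_1:=w(z)\sum_{k=1}^{N^3}\zeta_k(y)\cos(4^kz)\,e_3,\qquad
\sigma_0:=\sigma_1-\D\Big(w(z)\sum_{k=1}^{N^3}4^{-k}\chi(4^ky)\sin(4^kz)\Big).
\end{align*}
At each $y$, at most $N+2$ of the functions $\zeta_k-\chi(4^k\cdot)$ and at most one of the functions $(\D\chi)(4^k\cdot)$ are non--zero. Hence $\|\sigma_0\|_\infty\leq CN$. The terms of $\sigma_1$ have disjoint spectra in $z$, and $\|\D\zeta_k\|_2^2+16^k\|\zeta_k\|_2^2\leq C/N$. Hence $\|\D\sigma_1\|_2\leq CN$. On the other hand, orthogonality gives
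\begin{align}\label{eq:axis}
\|w\,\sigma_1(0,\cdot)\|_{\lebe^2(\R)}\geq C^{-1}N^{3/2}.
\end{align}

Suppose that $\sigma\in\lebe^\infty\cap\sobo^{1,2}$ and $\curl\sigma=\curl\sigma_1$. By the Sobolev inequality there is a constant $\bar\sigma$, $|\bar\sigma|\leq\|\sigma\|_\infty$, such that the curl--free field $\sigma_1-\sigma+\bar\sigma$ lies in $\lebe^6$. Let $\omega$ be a mollification of this field. Then $\hat\omega(\xi)$ is parallel to $\xi$, so that
\begin{align*}
\Big|\int_{\R^2}\hat\omega_3\dif\xi_1\dif\xi_2\Big|^2\leq\int_{\R^2}\frac{\xi_3^2}{|\xi|^4}\dif\xi_1\dif\xi_2\int_{\R^2}|\xi|^2|\hat\omega|^2\dif\xi_1\dif\xi_2.
\end{align*}
The first factor on the right does not depend on $\xi_3\neq0$. By Plancherel's theorem, $\|\omega_3(0,\cdot)\|_{\lebe^2(\R)}\leq C\|\D\omega\|_2$. Since $\sigma_1$ is bounded and continuous, we may let the mollification parameter tend to zero, and \eqref{eq:axis} yields
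\begin{align*}
N^{3/2}\leq C\big(\|\sigma\|_\infty+\|\D\sigma\|_2+N\big).
\end{align*}
Letting $N\to\infty$, we see that the bounded operator $\curl\colon\lebe^\infty\cap\sobo^{1,2}\to\lebe^2\cap\curl(\lebe^\infty)$ between Banach spaces is not open. By the Open Mapping Theorem, it is not surjective.
\end{remark}

\end{document}
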